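\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{plain}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\pr}{pr}

\title{Higman embeddings of residually torsion-free nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group embeds in a finitely presented residually torsion-free nilpotent group if and only if it is recursively presented and effectively residually torsion-free nilpotent. The same holds for residual $p$-finiteness, for every prime $p$. We give applications to word problems and to universal groups.
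\end{abstract}

\maketitle

\section{Introduction}

A \emph{Higman embedding theorem} for a class of groups describes the finitely generated subgroups of the finitely presented groups in the class. For the class of all groups, these are the recursively presented groups \cite{Hig61}. There are versions for groups with solvable word problem \cite{Cla67} and, recently, for groups of type $F_\infty$ and for simple groups \cite{OAIa,OAIb}. Residual properties are hard to preserve: the usual simulations of Turing machines by HNN extensions fail to be residually finite even for very simple machines \cite[\S1.1]{KMS17}. Kharlampovich, Myasnikov and Sapir posed the problem for residually finite groups \cite{KMS17}. Rauzy showed that a solvable word problem is not enough, since one must also be able to find the finite quotients by an algorithm, and he asked whether this is the only further obstruction \cite{Rau21}. We solve the corresponding problem for two classes in which the overgroup has to be approximated by nilpotent groups.

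\subsection{Residual torsion-free nilpotence}
A group is \emph{residually torsion-free nilpotent} if its homomorphisms to torsion-free nilpotent groups separate points. Write $U_n(\FF)$ for the group of upper unitriangular $n\times n$ matrices over $\FF$. Every finitely generated torsion-free nilpotent group embeds in some $U_n(\Z)$ \cite[Ch.~5]{Seg83}. We therefore call a finitely generated group $G$ \emph{effectively} residually torsion-free nilpotent if some algorithm lists homomorphisms $\pi_i:G\to U_{n_i}(\Q)$, given by the images of the generators, whose kernels intersect trivially.

\begin{Theorem}\label{thm:Q}
A finitely generated group embeds in a finitely presented residually torsion-free nilpotent group if and only if it is recursively presented and effectively residually torsion-free nilpotent.
\end{Theorem}

The overgroup is then bi-orderable, and residually $p$-finite for all primes $p$ at once \cite{Gru57}. Arguments with finite quotients do not reach this conclusion. Torsion-free nilpotent quotients cannot detect congruence conditions, and the topology they define has no nontrivial clopen sets. Combination theorems for this class are known, for instance for amalgams along retracts \cite{LMW26}, but we know of no earlier embedding theorem. As in Rauzy's setting, effectiveness is a real restriction.

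\begin{Proposition}\label{prop:obstruction}
Some finitely generated residually torsion-free nilpotent group has solvable word problem and embeds in no finitely presented residually nilpotent group.
\end{Proposition}

\subsection{Residual $p$-finiteness}
Replacing $\Q$ by $\FF_p$ above defines \emph{effectively residually $p$-finite} groups. Equivalently, an algorithm lists finite $p$-quotients that separate points.

\begin{Theorem}\label{thm:p}
Let $p$ be a prime. A finitely generated group embeds in a finitely presented residually $p$-finite group if and only if it is recursively presented and effectively residually $p$-finite.
\end{Theorem}

For example, the first Grigorchuk group embeds in a finitely presented residually $2$-finite group, because it has solvable word problem and its actions on the levels of the binary tree are computable. An infinite finitely presented residually finite $2$-group was recently constructed in \cite{OAIc}; Theorem~\ref{thm:p} allows one to prescribe a subgroup. We do not treat residually nilpotent groups with torsion at several primes.

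\subsection{Applications to word problems and universal groups}

\begin{Corollary}\label{cor:apps}
\leavevmode
\begin{enumerate}
\item For every computable function $f$, there is a finitely presented residually torsion-free nilpotent group whose word problem cannot be solved in time $f$.
\item There is a finitely presented residually torsion-free nilpotent group that contains every finitely generated torsion-free nilpotent group.
\item For every prime $p$, there is a finitely presented pro-$p$ group that contains every countably based pro-$p$ group.
\end{enumerate}
\end{Corollary}

Residually finite groups as in (1) were built in \cite{KMS17}; those groups have torsion. For odd $p$, statement (3) follows from theorems of Camina \cite{Cam97} and Ershov \cite{Ers05} on the Nottingham group. We know of no earlier proof for $p=2$.

\subsection{Method}
Our starting point is an idea of Jankiewicz and Schreve \cite{JS23}, who build on \cite{AF13}. To find $p$-quotients of an algebraically clean graph of free groups, they extend its partial automorphisms to global ones. They arrange that the extensions act unipotently on the quotients by a central filtration, and use them to reduce to partial identities. We apply this idea twice. In Proposition~\ref{prop:extend} the partial maps are the moves of a machine, and we extend them to unipotent transformations that respect a given function. In Proposition~\ref{prop:criterion} the partial map is the one in Higman's rope trick \cite{Hig61} (see also \cite{FZ26}), and we turn it into a partial identity inside a unipotent wreath product. Wreath products were used in a similar way for $p$-groups in \cite{Hig64}.

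The main new ingredient is a machine whose correctness can be certified by polynomial functions. Before it may apply the $j$th relator, it must check its input in the first $j$ nilpotent quotients. So the certificate for the $i$th quotient depends on only finitely many steps of its clock. Our clean machines are close to the $S$-machines of \cite{SBR02}. We also borrow the history tape from \cite{Ben73}, fibre products from \cite{Mih58}, and the use of machines with finite components from \cite{KMS17}.

\section{Polynomial functions on groups}

From now on $\FF$ is $\Q$ or $\FF_p$, and $U_n=U_n(\FF)$. A finite-dimensional representation is \emph{unipotent} if it is unitriangular in some basis. Unipotence passes to submodules, quotients, duals, extensions and tensor products. A group is \emph{residually unipotent} if its homomorphisms to the groups $U_n$ separate points. For finitely generated groups this is residual torsion-free nilpotence when $\FF=\Q$, and residual $p$-finiteness when $\FF=\FF_p$. Right-angled Artin groups, and in particular direct products of free groups, are residually unipotent over both fields \cite{DK92,Gru57}.

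\subsection{Notation and standard facts}
Let $B$ be a finitely generated group. A function $B\to\FF$ is \emph{polynomial} if it is a matrix coefficient of a unipotent representation. Equivalently, it is a polynomial in the entries of some homomorphism $B\to U_n$; compare \cite{Pas79,Lei02}. A map to a vector space or to $U_n$ is polynomial if its coordinates are. The following facts are immediate from the definition.

\begin{itemize}
\item Polynomial functions form an algebra $\PP(B)$. It is a union of finite-dimensional subspaces on which right translation is a unipotent action. Also $\PP(B\times B')=\PP(B)\otimes\PP(B')$.
\item Polynomial maps $B\to U_n$ form a group $\Pol(B,U_n)$ under pointwise multiplication. Call a map between groups \emph{regular} if it pulls polynomial functions back to polynomial functions. Homomorphisms and constants are regular, and so are pointwise products and inverses of regular maps.
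\item Call a set \emph{closed} if it is the common zero set of a family of polynomial functions. This defines a topology, for which regular maps are continuous. If $B$ is residually unipotent, then finite sets and retracts are closed, and any function on a finite subset extends to a polynomial function.
\end{itemize}

A function on a coset space $\Omega=D\backslash B$ is polynomial if its pullback to $B$ is. We define $\PP(\Omega)$ and closed subsets of $\Omega$ accordingly.

\begin{Lemma}\label{lem:sub}
Let $D$ be a subgroup of $B$.
\begin{enumerate}
\item If $D$ is closed, then $\PP(D\backslash B)$ separates points. Hence any function on a finite subset of $D\backslash B$ extends to a polynomial function.
\item Let $\psi:D\to U_n$ be a homomorphism that extends to a polynomial map $B\to U_n$. Then some $\beta\in\Pol(B,U_n)$ satisfies $\beta(bd)=\beta(b)\psi(d)$ for all $b\in B$ and $d\in D$.
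\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We use Chevalley's argument. Given $x\notin D$, pick $h\in\PP(B)$ with $h|_D=0$ and $h(x)\ne0$. Let $W\ni h$ be a finite-dimensional space invariant under right translation, and let $W_0$ consist of its elements that vanish on $D$. Then $D$ preserves $W_0$ and $x$ does not. Let $v$ span the top exterior power of $W_0$ inside that exterior power of $W$. By unipotence $D$ fixes $v$, whereas $x$ does not. So the polynomial map $Db\mapsto b^{-1}v$ separates $D$ from $Dx$. Its translates separate all pairs.

(2) Write the extension as $\Phi\circ\varrho$, where $\varrho:B\to U_m$ is a homomorphism and $\Phi:U_m\to U_n$ is polynomial in the entries. Let $\overline D$ be the Zariski closure of $\varrho(D)$ in $U_m$. By density, $\Phi$ is a homomorphism on $\overline D$. It suffices to find $\zeta:U_m\to\overline D$, polynomial in the entries, with $\zeta(yd)=\zeta(y)d$ for $d\in\overline D$. Then $\beta=\Phi\zeta\varrho$ works.

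Over $\FF_p$ every map is polynomial in the entries, and a transversal gives $\zeta$. Over $\Q$ we have $\overline D=\exp\mathfrak d$ for a Lie subalgebra $\mathfrak d$. Choose a basis $X_1,\dots,X_N$ of the Lie algebra of $U_m$ whose initial segments span subalgebras, with $X_1,\dots,X_l$ spanning $\mathfrak d$. The map $(s_j)\mapsto\exp(s_NX_N)\cdots\exp(s_1X_1)$ is a polynomial bijection $\Q^N\to U_m$ with polynomial inverse \cite[\S\S1.1--1.2]{CG90}. Let $\zeta$ be the product of the rightmost $l$ factors.
\end{proof}

\subsection{Wreath products and partial identities}
Form $\Pol(B,U_n)\rtimes B$, where $(bfb^{-1})(x)=f(xb)$.

\begin{Lemma}\label{lem:wreath}
Let $\Gamma$ be a finitely generated subgroup of $\Pol(B,U_n)\rtimes B$. For each $x\in B$, the map $fb\mapsto f(x)$ is polynomial on $\Gamma$. In particular, $\Gamma$ is residually unipotent if $B$ is.
\end{Lemma}

\begin{proof}
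Let $\Gamma$ act on functions $v:B\to\FF^n$ by $(fb\cdot v)(x)=f(x)v(xb)$. Choose a finite-dimensional space $W\subseteq\PP(B)$, invariant under right translation, that contains $1$ and the entries of the maps $f$ occurring in the generators. Let $W^j$ be the span of the $j$-fold products from $W$. The functions $v$ with $v_i\in W^{n-i}$ for all $i$ form a finite-dimensional $\Gamma$-module. Filter it by the conditions $v_i=0$ for $i>l$. On the successive quotients $W^{n-l}$, the group $\Gamma$ acts through $B$, so the module is unipotent. It contains the constant vectors, so the entries of $f(x)$ are matrix coefficients of it.
\end{proof}

For a subgroup $D\le B$, put $\Omega=D\backslash B$ and
\[
B^*=\langle B,t\mid [t,d]=1\ (d\in D)\rangle=F(\Omega)\rtimes B,
\]
where $F(\Omega)$ is free on the elements $t_{Db}=b^{-1}tb$. A map $f$ from $\Omega$ to a group defines a homomorphism $f^*$ on $F(\Omega)$ by $t_y\mapsto f(y)$. We extend it to a map on $B^*$ by $f^*(wb)=f^*(w)$. For $O\subseteq\Omega$, let
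\[
\Delta(O)=\langle t_y^{-1}t_z\mid y,z\in O\rangle .
\]

\begin{Lemma}\label{lem:hnn}
Suppose that $B$ is residually unipotent and $D$ is closed.
\begin{enumerate}
\item If $f:\Omega\to U_n$ is polynomial, then so is $f^*:B^*\to U_n$.
\item The group $B^*$ is residually unipotent.
\item If $O\subseteq\Omega$ is nonempty and closed, then $\Delta(O)B$ is closed in $B^*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The element $x\mapsto f(Dx^{-1})$ of $\Pol(B,U_n)$ commutes with $D$. Sending $t$ to it defines a homomorphism $B^*\to\Pol(B,U_n)\rtimes B$. Evaluation at $1$ gives $f^*$, so Lemma~\ref{lem:wreath} applies.

(2) Since $B$ is a retract, we need only consider $1\ne w\in F(\Omega)$. Choose a homomorphism $\eta:F(\Omega)\to U_n$ with $\eta(w)\ne I$. By Lemma~\ref{lem:sub}(1), some polynomial $f$ has $f(y)=\eta(t_y)$ for all $t_y$ occurring in $w$. Then $f^*(w)\neq f^*(1)$, so $w$ survives in a unipotent representation.

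(3) Fix $o\in O$. Define an endomorphism $\nu$ of $F(\Omega)$ by $t_y\mapsto t_o^{-1}t_y$ for $y\in O$ and $t_y\mapsto1$ otherwise. It is a retraction onto $\Delta(O)$. Given $w\notin\Delta(O)$, choose $\eta:F(\Omega)\to U_n$ with $\eta(w)\ne\eta(\nu(w))$. Let $T$ consist of $o$ and the indices occurring in $w$. Choose a polynomial $f:\Omega\to U_n$ with $f(y)=\eta(t_y)$ on $T$. As $O$ is closed, some $\chi\in\PP(\Omega)$ is $0$ on $O$ and $1$ on $T- O$. Put
\[
f_1=(1-\chi)f(o)^{-1}f+\chi I,
\]
which is again a polynomial map to $U_n$. Then $f^*-f_1^*$ vanishes on $\Delta(O)B$, and on $wB$ it equals $\eta(w)-\eta(\nu(w))\ne0$.
\end{proof}

\section{Machines}

In this section and the next, fix $G=\langle X\mid r_1,r_2,\dots\rangle$ with $X$ finite and $(r_j)$ computable. Fix also a computable sequence $\pi_i:G\to U_{n_i}$, $i\ge1$, that separates points. After replacing $\pi_i$ by $\pi_1\oplus\dots\oplus\pi_i$, each finite subset of $G$ is embedded by some $\pi_i$.

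Let $F=F(X)$, and regard $\pi_i$ also as a homomorphism on $F$. We can compute a finite set $R_i$ that normally generates its kernel in $F$. This is clear over $\FF_p$. Over $\Q$, conjugate the image into $U_{n_i}(\Z)$, and use that presentations of finitely generated subgroups of polycyclic groups are computable \cite{BCRS91}.

\subsection{Machine notation}
A \emph{register group} is a direct product of finitely many finitely generated free groups. A map $\iota:A\to C$ of register groups is \emph{affine} if $\iota(a)=\alpha(a)c$ for a homomorphism $\alpha$ and some $c\in C$. Left and right translations are affine. An affine map is a \emph{closed embedding} if its image is closed and $\iota^*:\PP(C)\to\PP(A)$ is onto; it is then injective. An affine map is a closed embedding whenever $\alpha$ has a left inverse. Direct products and composites of closed embeddings are closed embeddings.

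A \emph{move} on $C$ is a partial bijection $\iota(a)\mapsto\iota'(a)$, where $\iota,\iota':A\to C$ are closed embeddings. A \emph{machine} is a register group $C$ with a finite set of moves $\theta$, each with an \emph{output} $\phi(\theta)\in F$. Its graph has vertex set $C$, and an edge from $c$ to $\theta(c)$ whenever the latter is defined. Paths may cross edges in either direction. The output of a path is the product of the outputs of its edges, inverted for edges crossed backwards.

A machine is \emph{clean} if each move has the form $m_\theta a\mapsto m'_\theta a$ for $a\in C_\theta$, where $C_\theta$ is the product of some of the factors of $C$.

\begin{Definition}
A machine \emph{presents} $G$ if the following hold.
\begin{enumerate}
\item[(M1)] Every $r_j$ is the output of a closed path at $1$.
\item[(M2)] For each $i$ there is a polynomial map $g:C\to\Mat_{n_i}(\FF)$ with $g(1)=I$ and $g(\theta(c))=g(c)\,\pi_i(\phi(\theta))$ along every edge.
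\item[(M3)] For each $c$ outside the component of $1$, there is $g\in\PP(C)$ that is constant along every edge and has $g(1)=0\neq g(c)$.
\end{enumerate}
\end{Definition}

\subsection{Stacks and paths}
Let $S=F(a,b)$ and $b_l=a^{-l}ba^l$. Define an endomorphism $\sigma$ by $\sigma(a)=b_0^{-1}b_1$ and $\sigma(b)=b_0^{-1}b_2$. For $j\ge1$, put $\sigma_j(y)=a^j\sigma(y)$. We think of $\sigma_j$ as pushing the symbol $j$ onto a stack.

\begin{Lemma}\label{lem:stack}
The maps $\sigma_j:S\to S$ are closed embeddings. Their images are pairwise disjoint and do not contain $1$. Moreover $|\sigma_j(y)|>|y|$ for all $y$.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lem:hnn} with $B=\langle a\rangle$, $D=1$ and $t=b$, so that $B^*=S$ and $\Omega=\Z$. The group $\sigma(S)=\Delta(\{0,1,2\})$ is the intersection of $\Delta(\{0,1,2\})B$ with the kernel of $S\to B$, so it is closed. Given a homomorphism $\eta:S\to U_n$, choose a polynomial $f:\Z\to U_n$ with values $I,\eta(a),\eta(b)$ at $0,1,2$. Then $f^*\circ\sigma=\eta$. So $\sigma$ is a closed embedding, and hence so is $\sigma_j$.

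The exponent sum of $a$ in $\sigma_j(y)$ is $j$, which gives the second claim. The substitution $b_0\mapsto1$, $b_1\mapsto a$, $b_2\mapsto b$ takes $\sigma(y)$ to $y$, so $\sigma(y)$ has length at least $|y|$ in the $b_l$. Thus the reduced word $\sigma_j(y)$ has at least $|y|$ letters $b^{\pm1}$, and also a letter $a$.
\end{proof}

The next lemma provides a substitute for clopen neighbourhoods of a finite computation.

\begin{Lemma}\label{lem:path}
Let $\mathcal T$ be a finite set of moves on $C$. Let $c_0,\dots,c_n$ be distinct points with $c_t=\tau_t(c_{t-1})$, where $\tau_t\in\mathcal T$. Let $Y$ be a closed set containing none of them. Then there are $\chi_0,\dots,\chi_n\in\PP(C)$ such that:
\begin{enumerate}
\item $\chi_t(c_t)=1$, and $\chi_t$ vanishes on $Y$ and at $c_s$ for $s\ne t$;
\item $\chi_t$ vanishes on each domain and each image of a move of $\mathcal T$ that does not contain $c_t$;
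\item $\chi_t\circ\tau_t=\chi_{t-1}$ on the domain of $\tau_t$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The set on which $\chi_s$ must vanish is closed and omits $c_s$. Choose $\chi_{s,s}$ vanishing on it, with $\chi_{s,s}(c_s)=1$. Moves are parametrized by closed embeddings, so we can transport this function forwards and backwards along the path. That is, there are $\chi_{s,t}\in\PP(C)$ for all $t$ with $\chi_{s,t}\circ\tau_t=\chi_{s,t-1}$ on the domain of $\tau_t$. In particular $\chi_{s,t}(c_t)=1$. Put $\chi_t=\prod_s\chi_{s,t}$.
\end{proof}

\subsection{Construction of the machine}

\begin{Proposition}\label{prop:machine}
There is a clean machine that presents $G$.
\end{Proposition}

\begin{proof}
Let $P=F\times F\times F$, and let $\Sigma$ consist of $1$, the standard generators of $P$ and their inverses. For $j\geq1$, let $P_j\le P$ be generated by the finitely many elements
\[
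(r_j,1,1),\qquad (1,r,1)\quad(r\in R_j),\qquad (1,x,x)\quad (x\in X).
\]
It contains $(1,r,1)$ for every $r\in\ker\pi_j$. Spell these generators as words $w_1,\dots,w_m$ over $\Sigma$, and call $\#\,\square\, w_1\,\square\, w_2\cdots\square\, w_m\,\square$ the \emph{$j$th block}. Concatenating the blocks gives a computable infinite word.

\begin{step}
We build a clock that prints this word.
\end{step}

Take a Turing machine that prints the word, and store its tape in two stacks. We obtain a deterministic automaton that starts in state $0$ with empty stacks and runs forever. The only instruction for state $0$ pushes end markers. Each other instruction is determined by a state and the two top symbols; it pops those symbols, pushes fixed words and changes the state. \emph{Label} each instruction by the symbol it prints, or by $1\in\Sigma$ if it prints nothing. Add a third stack, onto which instruction number $j$ pushes $j$.

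Number the states and stack symbols, and use the maps $\sigma_j$ for pushing. The instructions become moves on $Z=\Z\times S^3$. By Lemma~\ref{lem:stack} their domains are pairwise disjoint. Because of the third stack, their images are pairwise disjoint and omit $1$. The run of the automaton is a sequence of distinct points $z_0=1,z_1,z_2,\dots$ with $z_t=\tau_t(z_{t-1})$.

\begin{step}
We let the clock act on $P$.
\end{step}

Let $C_0=Z\times\Z\times P$, with elements $(z,\epsilon,\xi)$. We call $\epsilon$ the \emph{mode}. Each instruction $\tau$ gives moves $(z,\epsilon,\xi)\mapsto(\tau(z),\epsilon',\xi')$ on $C_0$, according to its label:
\[
\begin{array}{lll}
\text{label }y\in\Sigma: & (0,\xi)\mapsto(0,\xi)\ \text{ and }\ (1,\xi)\mapsto(1,\xi y);\\[2pt]
\text{label }\square: & (\epsilon,\xi)\mapsto(\epsilon',\xi), & \text{one move for each }\epsilon,\epsilon'\in\{0,1\};\\[2pt]
\text{label }\#: & (0,(u,1,1))\mapsto(0,(u,u,1)).
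\end{array}
\]
Write $c(u)=(z_0,0,(u,1,1))$, so that $c(1)=1$. We claim:
\begin{enumerate}
\item[(a)] for each $j$, a path joins $c(r_j)$ to $1$;
\item[(b)] for each $i$, there is a polynomial map $g:C_0\to\Mat_{n_i}(\FF)$ that is constant along edges and has $g(c(u))=\pi_i(u)$.
\end{enumerate}

For (a), note that in mode $0$ the clock can run back and forth inside a block without changing $\xi$. We can switch to mode $1$ at a symbol $\square$ and back at the next one. So inside the $l$th block we can multiply $\xi$ on the right by any element of $P_l$. Start at $c(r_j)$. Crossing $\#$ turns $(r_j,1,1)$ into $(r_j,r_j,1)$. As $r_j\in\ker\pi_l$ for every $l$, we can return to $(r_j,1,1)$ and cross the next $\#$. In the $j$th block we can reach $\xi=1$. Now run the clock back to $z_0$ in mode $0$.

For (b), define maps on $P$ by
\[
h_j(u,v,w)=\pi_i(u)-I\quad(0\le j<i),\qquad h_i(u,v,w)=\pi_i(vw^{-1})-I,\qquad h_{i+1}=0 .
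\]
Then $h_j$ is invariant under right multiplication by $P_j$, and $h_j(u,1,1)=h_{j+1}(u,u,1)$ for $0\le j\le i$. Let $j(t)$ be the number of symbols $\#$ printed by time $t$. Let $\xi_t\in P$ be the product of the labels since the latest $\square$ or $\#$, or since time $0$ if there is none. Let $T$ be the first time with $j(T)=i+1$. For $t\le T$ put
\[
g_t(\epsilon,\xi)=(1-\epsilon)\,h_{j(t)}(\xi)+\epsilon\, h_{j(t)}(\xi\xi_t^{-1}).
\]
Then $g_T=0$, and for $t<T$ every move arising from $\tau_{t+1}$ satisfies
\begin{equation}\label{eq:step}
g_t(\epsilon,\xi)=g_{t+1}(\epsilon',\xi').
\end{equation}
Indeed, for a label $y\in\Sigma$ we have $\xi_{t+1}=\xi_ty$. For the label $\square$ we have $\xi_t\in P_{j(t)}$ and $\xi_{t+1}=1$. For the label $\#$ we use the identity relating $h_j$ to $h_{j+1}$.

Apply Lemma~\ref{lem:path} to the clock and the points $z_0,\dots,z_T$, with $Y=\emptyset$, and set
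\[
g(z,\epsilon,\xi)=I+\sum_{t=0}^T\chi_t(z)\,g_t(\epsilon,\xi).
\]
Then $g(c(u))=\pi_i(u)$. Consider any edge arising from an instruction $\tau$. By Lemma~\ref{lem:path}(2) and $g_T=0$, the values of $g-I$ at its two ends are
\[
\sum\chi_t(z)\,g_t(\epsilon,\xi)\qquad\text{and}\qquad\sum\chi_{t+1}(\tau(z))\,g_{t+1}(\epsilon',\xi'),
\]
both summed over those $t<T$ with $\tau_{t+1}=\tau$. They agree by Lemma~\ref{lem:path}(3) and \eqref{eq:step}.

\begin{step}
We add two guiding stacks and obtain a machine that presents $G$.
\end{step}

List the moves of Step 2 and their inverses as $\vartheta_1,\dots,\vartheta_m$. On $C=C_0\times S\times S$, take the \emph{guided moves}
\[
(c,\sigma_j(y),y')\mapsto(\vartheta_j(c),y,\sigma_j(y')),
\]
all with trivial output. The elements $(c(u),y,y')$ form a direct factor $Y=F\times S\times S$ of $C$. For each standard generator of $Y$, add a \emph{free move} with domain $Y$ that multiplies on the right by that generator. Its output is the $F$-coordinate of the generator.

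To check (M1), start at $1$. Use free moves to set $u=r_j$ and to load the first guiding stack with the sequence of moves from (a). This has output $r_j$. Guided moves now lead to a point of $Y$ with $u=1$, and free moves with trivial output lead back to $1$. For (M2), pull back the map from (b) to $C$.

For (M3), let $c$ lie outside the component of $1$. That component contains $Y$, so the component of $c$ has only guided edges. Guided moves have pairwise disjoint domains and pairwise disjoint images. Each shortens the first guiding stack and lengthens the second. So the component of $c$ is a finite directed path $c_0,\dots,c_n$. Apply Lemma~\ref{lem:path} to this path, the guided moves and $Y$, and put $g=\sum_t\chi_t$. Then $g(c)=1$ and $g|_Y=0$. If $\tau$ is a guided move and $x$ lies in its domain, then
\[
g(x)=\sum_{t:\ \tau_{t}=\tau}\chi_{t-1}(x)=\sum_{t:\ \tau_{t}=\tau}\chi_{t}(\tau(x))=g(\tau(x)).
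\]

\begin{step}
We make the machine clean.
\end{step}

Write the moves of Step 3 as $\theta:\alpha_\theta(a)c_\theta\mapsto\beta_\theta(a)c'_\theta$. Let $A$ be the direct product of their parameter groups, and regard all $\alpha_\theta,\beta_\theta$ as homomorphisms $A\to C$ by composing with the projections. Choose distinct nonzero integers $q_\theta,q'_\theta$, and let $\mathcal Q$ consist of these and $0$. For $q\in\mathcal Q$, let $\gamma_q:A\to C$ be $\alpha_\theta$, $\beta_\theta$ or the trivial homomorphism, according as $q$ is $q_\theta$, $q'_\theta$ or $0$. On $M=\Z\times C\times A$ take the moves
\begin{align*}
(q,c,a)&\mapsto(q,\gamma_q(x)c,xa)&&\text{for $q\in\mathcal Q$ and each standard generator $x$ of $A$},\\
(0,c,1)&\mapsto(q,c,1)&&\text{for $q\in\mathcal Q-\{0\}$},\\
(q_\theta,c_\theta,a)&\mapsto(q'_\theta,c'_\theta,a)&&\text{for each $\theta$}.
\end{align*}
The first two kinds have trivial output, and the third has output $\phi(\theta)$. This machine is clean.

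Define $\nu:\mathcal Q\times C\times A\to C$ by $\nu(q,c,a)=\gamma_q(a)^{-1}c$. Moves of the first two kinds preserve the fibres of $\nu$ and connect each fibre. Edges of the third kind map onto the edges of the old machine, with the same outputs. So (M1) persists, and $\nu$ induces a bijection on components. For $g$ polynomial on $C$, the map $g\circ\nu$ extends to a polynomial map on $M$, by interpolation in $q$. This gives (M2), and (M3) for points with $q\in\mathcal Q$. For a point with $q\notin\mathcal Q$, use a polynomial function of the first coordinate that vanishes on $\mathcal Q$ but not at $q$.
\end{proof}

\section{Residually unipotent embeddings}

\subsection{The group of a clean machine}
Let $M$ be the machine of Proposition~\ref{prop:machine}. Let $\Theta$ be its set of moves $\theta:m_\theta a\mapsto m'_\theta a$, $a\in M_\theta$, and let $\pr_\theta:M\to M_\theta$ be the projection. The multiple HNN extension
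\[
K=\langle M,\Theta\mid[\theta,a]=1\ (\theta\in\Theta,\ a\in M_\theta)\rangle
\]
is a right-angled Artin group, so it is residually unipotent. Killing $M$ gives a retraction $\rho$ onto the free group $E=\langle\Theta\rangle$. Outputs define a homomorphism $\phi:E\to F$.

Define $\lambda:E\to K$ by $\lambda(\theta)=m_\theta\,\theta\, (m'_\theta)^{-1}$, and let $L=\lambda(E)$. Since $\rho\lambda$ is the identity, $L$ is a retract and hence closed. Let $\Omega=L\backslash K$, with base point $\omega=L$. For $c$ in the domain of $\theta$ we have
\begin{equation}\label{eq:sim}
\omega\, c\,\theta=\omega\,\theta(c).
\end{equation}

Each move extends to a translation of all of $M$. So $K$ acts on the set $M$ by $c\cdot m=cm$ and $c\cdot\theta=m'_\theta m_\theta^{-1}c$. The subgroup $L$ fixes $1$, and we obtain a map
\[
\mu:\Omega\to M,\qquad\mu(\omega k)=1\cdot k,\qquad\text{with }\ \mu(ym)=\mu(y)m\ \text{ and }\ \mu(\omega m)=m .
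\]
As a function of $k$, it is the pointwise inverse of one homomorphism times another, so it is regular.

Let $\Gamma$ be the connected graph whose vertices are the $M$-orbits in $\Omega$, and whose edges are the pairs $(\theta,Y)$ with $Y$ an $M_\theta$-orbit. The edge $(\theta,Y)$ runs from $YM$ to $Y\theta M$. The edges $(\theta,\omega m_\theta M_\theta)$ are loops at $\omega M$, which we call \emph{basic}.

\begin{Proposition}\label{prop:extend}
Let $V$ be a unipotent right $E$-module and let $g:\Omega\to V$ be polynomial. Let $\Gamma_0\subseteq\Gamma$ be a connected subgraph containing the basic loops. Suppose that $g(y\theta)=g(y)\theta$ whenever $(\theta,Y)$ is an edge of $\Gamma_0$ and $y\in Y$. Then some $E$-equivariant polynomial map $\tilde g:\Omega\to V$ agrees with $g$ on every vertex of $\Gamma_0$.
\end{Proposition}

\begin{proof}
Put $\delta_\theta(y)=g(y\theta)\theta^{-1}-g(y)$ and
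\[
\kappa_\theta(y,z)=\delta_\theta\bigl(y\cdot\pr_\theta(\mu(y)^{-1}\mu(z))\bigr).
\]
The map $\kappa_\theta$ is polynomial on $\Omega\times\Omega$. It satisfies $\kappa_\theta(y,y)=\delta_\theta(y)$, and $\kappa_\theta(ya,z)=\kappa_\theta(y,z)$ for $a\in M_\theta$. Also $\kappa_\theta(y,\cdot)=0$ if $(\theta,yM_\theta)$ is an edge of $\Gamma_0$.

Choose a finite-dimensional $K$-invariant space $W\subseteq\PP(\Omega)$ with $\kappa_\theta\in W\otimes W\otimes V$ for all $\theta$. View $\mathcal H=W\otimes V$ as a space of maps $\Omega\to V$. It is a unipotent $E$-module under $(h*e)(z)=h(ze^{-1})e$. Define permutations of $\Omega\times\mathcal H$ by
\[
(y,h)\,m=(ym,h),\qquad (y,h)\,\theta=\bigl(y\theta,\ (h-\kappa_\theta(y,\cdot))*\theta\bigr).
\]
Here $\theta$ commutes with $M_\theta$, so this is an action of $K$. Along an edge of $\Gamma_0$ we have $(y,0)\theta=(y\theta,0)$. In particular $L$ fixes $(\omega,0)$, so there is a $K$-equivariant section $y\mapsto(y,h_y)$ with $h_\omega=0$. As $\Gamma_0$ is connected, $h_y=0$ on all its vertices.

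The functions $(y,h)\mapsto w(y)+\ell(h)$, with $w\in W$ and $\ell\in\mathcal H^*$, form a $K$-module. It has submodule $W$ and quotient $\mathcal H^*$, so it is unipotent. Hence $y\mapsto h_y$ is polynomial, and so is
\[
\tilde g(y)=g(y)+h_y(y).
\]Finally, $\tilde g(y\theta)=g(y\theta)+(h_y(y)-\delta_\theta(y))\theta=\tilde g(y)\theta$.
\end{proof}

\begin{Corollary}\label{cor:orbit}
\leavevmode
\begin{enumerate}
\item Every $r_j$ lies in $\phi(E\cap L)$.
\item For each $i$, some polynomial map $f_i:\Omega\to U_{n_i}$ has $f_i(\omega e)=\pi_i(\phi(e))$ for all $e\in E$.
\item The orbit $O=\omega E$ is closed in $\Omega$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) By \eqref{eq:sim}, a closed path from (M1) spells an element $e\in E$ with $\omega e=\omega$.

(2) Let $E$ act on $\Mat_{n_i}(\FF)$ by right multiplication through $\pi_i\phi$, and take $g$ from (M2). Apply Proposition~\ref{prop:extend} to $g\circ\mu$, with $\Gamma_0$ the union of the basic loops. The resulting map sends $\omega e$ to $\pi_i(\phi(e))$. Replace its entries on and below the diagonal by those of $I$.

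(3) Let $y\notin O$. It suffices to find an $E$-invariant polynomial function that vanishes at $\omega$ but not at $y$. We may move $y$ in its $E$-orbit so that $yM$ is as close as possible to $\omega M$ in $\Gamma$.

If $y=\omega c$ with $c\in M$, then $c$ lies outside the component of $1$, by \eqref{eq:sim}. Take $g$ from (M3), and apply Proposition~\ref{prop:extend} to $g\circ\mu$ and the basic loops, with $V=\FF$.

Otherwise, let $\Gamma_0$ consist of the basic loops and a geodesic from $\omega M$ to $yM$, with last edge $(\theta,Y)$. Let $Y'$ be whichever of $Y$ and $Y\theta$ lies in $yM$. Then $y\notin Y'$, since otherwise one of $y\theta^{\pm1}$ would be closer to $\omega M$. The map $\mu$ is injective on $yM$, and $\mu(Y')$ is a coset of $M_\theta$. So some $g_1\in\PP(M)$ vanishes on $\mu(Y')$ but not at $\mu(y)$.

The map $z\mapsto z\mu(z)^{-1}$ collapses each $M$-orbit to one of its points. Composing it with a function from Lemma~\ref{lem:sub}(1), we get $g_2\in\PP(\Omega)$ that is $1$ on $yM$ and $0$ on the other vertices of $\Gamma_0$. The function $g_2\cdot(g_1\circ\mu)$ is nonzero at $y$. It vanishes at $\omega$ and at both ends of every edge of $\Gamma_0$. Apply Proposition~\ref{prop:extend} to it.
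\end{proof}

\subsection{Residual unipotence criterion for the rope trick}

\begin{Proposition}\label{prop:criterion}
Let $J$ be a finitely generated residually unipotent group and let $D\le J$ be closed. Let $\psi:D\to G$ be a homomorphism such that each $\pi_i\psi$ extends to a polynomial map $J\to U_{n_i}$. Then the HNN extension
\[
H=\langle J\times G,\ s\mid s^{-1}(d,1)s=(d,\psi(d))\ (d\in D)\rangle
\]
is residually unipotent.
\end{Proposition}

\begin{proof}
Write a nontrivial $h\in H$ as a reduced word, with coefficients $(j_l,g_l)\in J\times G$. Choose $\pi=\pi_i$ that is injective on the finite set consisting of $1$, the $g_l$, and the $\psi(j_l)$ with $j_l\in D$. By Lemma~\ref{lem:sub}(2), some $\beta\in\Pol(J,U_{n_i})$ satisfies $\beta(xd)=\beta(x)\pi\psi(d)$.

View the elements of $\pi(G)$ as constant maps, and let
\[
B=\langle J,\pi(G),\beta\rangle\le\Pol(J,U_{n_i})\rtimes J .
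\]
This group contains $J\times\pi(G)$, and $\beta^{-1}d\beta=d\cdot\pi\psi(d)$ for $d\in D$. It is residually unipotent by Lemma~\ref{lem:wreath}. Since $D$ is closed in the retract $J$, it is closed in $B$. So $B^*=\langle B,t\mid[t,D]=1\rangle$ is residually unipotent by Lemma~\ref{lem:hnn}(2).

We can also view $B^*$ as an HNN extension of $B$ with stable letter $t\beta$, which conjugates $D$ to the graph of $\pi\psi$. Hence $(j,g)\mapsto j\pi(g)$ and $s\mapsto t\beta$ define a homomorphism $H\to B^*$. By the choice of $\pi$, a coefficient of $h$ is trivial, or lies in one of the associated subgroups, only if the same is true of its image, and conversely. By Britton's lemma, $h$ has nontrivial image in $B^*$.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorems~\ref{thm:Q} and~\ref{thm:p}]
A finitely generated subgroup of a finitely presented group is recursively presented. We can list all homomorphisms from a finitely presented group to the groups $U_n$, by testing its relations on tuples of matrices. Restricting them to the subgroup proves that the conditions are necessary. For sufficiency, we keep the notation above.

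\setcounter{step}{0}
\begin{step}
We construct $J$ and a closed subgroup $D$.
\end{step}

Let $J=\langle K,t\mid[t,L]=1\rangle=F(\Omega)\rtimes K$. It is finitely presented because $L$ is finitely generated, and it is residually unipotent by Lemma~\ref{lem:hnn}(2). Let $D=\langle E,t^{-1}Et\rangle$. The group $E$ normalizes $\Delta(O)$, and
\begin{equation}\label{eq:conj}
t^{-1}et=e\,t_{\omega e}^{-1}\,t_\omega\qquad(e\in E).
\end{equation}
So $D=\Delta(O)\rtimes E$. This is the intersection of $\Delta(O)K$ with the preimage of $E$ under $J\to K$. The first set is closed by Corollary~\ref{cor:orbit}(3) and Lemma~\ref{lem:hnn}(3). The second is closed because $E$ is a retract of $K$.

\begin{step}
We construct $\psi$ and a residually unipotent group $H$ containing $G$.
\end{step}

Let $\bar\phi:E\to G$ be induced by $\phi$. The $\pi_i$ separate the points of $G$, so Corollary~\ref{cor:orbit}(2) shows that $f(\omega e)=\bar\phi(e)$ is a well-defined map $O\to G$. Put
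\[
\psi(we)=f^*(w)\,\bar\phi(e)\qquad(w\in\Delta(O),\ e\in E).
\]
For $y,z\in O$ we have $f^*(t_{ye}^{-1}t_{ze})=\bar\phi(e)^{-1}f^*(t_y^{-1}t_z)\bar\phi(e)$, so $\psi:D\to G$ is a homomorphism. It equals $\bar\phi$ on $E$, and by \eqref{eq:conj} it is trivial on $t^{-1}Et$. The map
\[
wk\mapsto f_i^*(w)\,\pi_i\phi\rho(k)\qquad(w\in F(\Omega),\ k\in K)
\]
extends $\pi_i\psi$, and it is polynomial on $J$ by Lemma~\ref{lem:hnn}(1). So the group $H$ of Proposition~\ref{prop:criterion} is residually unipotent. It contains $G$.

\begin{step}
The group $H$ is finitely presented.
\end{step}

The group $H$ is generated by $J$, $X$ and $s$. Its defining relations are the $r_j$, together with the following finitely many: the relations of $J$, the commutators of the generators of $J$ with $X$, and
\[
s^{-1}\theta s=\theta\,\phi(\theta),\qquad [s,t^{-1}\theta t]=1\qquad(\theta\in\Theta).
\]
The finitely many relations imply $s^{-1}es=e\,\phi(e)$ and $[s,t^{-1}et]=1$ for all $e\in E$. By Corollary~\ref{cor:orbit}(1), there is $e\in E\cap L$ with $\phi(e)=r_j$. Then $e=t^{-1}et$ in $J$, so $e=s^{-1}es=e\,r_j$. Thus every relation $r_j$ is redundant.
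\end{proof}

\section{Groups of elementary matrices}

Let $\Lambda$ be $\Z$ if $\FF=\Q$, and $\FF_p$ otherwise. Let $\mathfrak A$ be a quotient of the free associative $\Lambda$-algebra on a finite alphabet, and let $\mathfrak m$ be the ideal generated by the letters. Let $G(\mathfrak A)\le GL_3(\mathfrak A)$ be generated by the matrices $e_{ij}(x)=I+xE_{ij}$, where $i\ne j$ and $x$ is a letter. For distinct $i,j,k$ we have $[e_{ik}(w),e_{kj}(w')]=e_{ij}(ww')$. So for each nonempty word $w$, the matrix $e_{ij}(w)$ lies in the $|w|$th term of the lower central series of $G(\mathfrak A)$. Repeatedly halving $w$ expresses it as a word of length $O(|w|^2)$ in the generators.

Suppose that $\mathfrak A$ is obtained by setting a decidable set of nonempty words equal to zero. The nonzero words then form a decidable basis, so $G(\mathfrak A)$ has solvable word problem. Its actions on $(\mathfrak A/\mathfrak m^d)^3\otimes\FF$ are unipotent and computable, and they separate points. By Theorems~\ref{thm:Q} and~\ref{thm:p}, it embeds in a finitely presented residually unipotent group $H(\mathfrak A)$.

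\begin{proof}[Proof of Corollary~\ref{cor:apps}]
We use the alphabet $\{x,y\}$ and the words $w_l=yx^ly$ for $l\ge1$.

(1) Given a decidable set $\mathcal S$ of positive integers, impose $w_l=0$ for $l\in\mathcal S$. Then $e_{12}(w_l)=1$ if and only if $l\in\mathcal S$. So membership in $\mathcal S$ reduces to the word problem of $H(\mathfrak A)$ in time polynomial in $l$. There are decidable sets whose complexity exceeds any given computable bound.

(2) Impose $w_lw_{l'}=0$ whenever $l'\ne l+1$. Put $N_l=w_lE_{l,l+1}$, with matrix indices taken modulo $3$. Then $N_lN_{l'}=0$ unless $l'=l+1$, and the products $N_lN_{l+1}\cdots N_{l'}$ are linearly independent. So the elements $I+N_l$ generate a copy of $\bigcup_nU_n(\Lambda)$. Take $\Lambda=\Z$.

(3) Use the same relations with $\Lambda=\FF_p$, and let $H=H(\mathfrak A)$. Its pro-$p$ completion $\widehat H_p$ is a finitely presented pro-$p$ group. Successive disjoint diagonal blocks give commuting subgroups $B_n\cong U_n(\FF_p)$ of $H$, for $n\ge2$. The group $B_n$ lies in the $n$th term of the lower central series. So the inclusions extend to a continuous homomorphism $\prod_nB_n\to\widehat H_p$.

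The kernel is normal and meets each $B_n$ trivially, so it is central. The upper left copy of $U_{n-1}(\FF_p)$ meets the centre of $B_n$ trivially. Hence $\prod_nU_n(\FF_p)$ embeds in $\widehat H_p$. Every countably based pro-$p$ group embeds in a countable product of finite $p$-groups, and so in this product.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
As in \cite{Rau21}, we encode halting times in the depth of certain elements. Take $\Lambda=\Z$ and the alphabet $\{a,b,x,y\}$. Impose $ax^nb=ax^ny^mb$ whenever the $n$th Turing machine halts after exactly $m\ge1$ steps. Subwords of these forms cannot overlap. So each word is equivalent to only finitely many words, among which there is a unique shortest one, and it can be computed. The equivalence classes form a basis of $\mathfrak A$, and $G(\mathfrak A)$ has solvable word problem.

The ideal $\mathfrak m^d$ is spanned by the classes that contain a word of length at least $d$. So $\mathfrak A/\mathfrak m^d$ is free abelian of finite rank, and $\bigcap_d\mathfrak m^d=0$. Thus $G(\mathfrak A)$ is residually torsion-free nilpotent.

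Suppose that $G(\mathfrak A)$ lies in a finitely presented residually nilpotent group. Given $n$, we can search for a finite nilpotent quotient of that group in which the nontrivial element $e_{12}(ax^nb)$ survives. The search terminates, as finitely generated nilpotent groups are residually finite. If the $n$th machine halts after $m$ steps, then this element lies in the $m$th term of the lower central series, so the quotient has class at least $m$. This bounds the halting time computably in $n$, which is impossible.
\end{proof}

\end{document}
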